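\documentclass{amsart}

\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title[Translational Tiling of the Plane with Two Tiles]{A Short Proof of the Undecidability of Translational Tiling of the Plane with Two or More Tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yang and Zhang proved in 2025 that no algorithm decides whether $4$ given (possibly disconnected) polyominoes tile the plane by translations. The MIT--ULB CompGeom Group then lowered the number to $3$. We give a short proof of these theorems which needs only $2$ polyominoes, the least possible number. One of the two has six cells. Apart from the undecidability of Wang's domino problem, the proof is self-contained.
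\end{abstract}

\maketitle

\section{Introduction}

Many undecidability results in geometry go back to a single question of Wang \cite{wang61}. A \textit{Wang tile} is a unit square whose four sides are colored. A finite set $W$ of Wang tiles \textit{tiles the plane} if one can put a member of $W$ at every point of $\Z^2$, without rotating it, so that touching sides have equal colors. \textit{Wang's domino problem} is to decide whether a given $W$ tiles the plane. Berger's answer is the only external result that we use.

\begin{theorem}[\cite{b66}]\label{thm_berger}
No algorithm decides whether a given finite set of Wang tiles tiles the plane.
\end{theorem}

Here the number of tiles is necessarily unbounded. Ollinger \cite{o09} asked what happens when the number of tiles is fixed and their shapes vary. As in \cite{yz4}, a \textit{polyomino}, or \textit{tile}, is a finite nonempty set of \textit{cells} of $\Z^2$, connected or not. A \textit{tiling} is a partition of $\Z^2$ into translates of the given tiles. (Viewing cells as unit squares and allowing real translations gives the same problem, since a tiling of $\mathbb{R}^2$ induces a tiling of a generic translate of $\Z^2$.)

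\begin{problem}[Translational tiling with $k$ polyominoes]\label{pro_main}
Fix $k\geq 1$. Given $k$ polyominoes, decide whether they admit a tiling.
\end{problem}

The case $k=1$ is decidable \cite{bn91,b20,gt21}. Ollinger proved undecidability for $k=11$. This was improved to $10$ and $9$ by Yang \cite{y10,y9}, to $8$ and $7$ by Yang and Zhang \cite{yz8,yz7}, and to $5$ by Kim \cite{k5}. Yang and Zhang \cite{yz4} reached $k=4$ with an encoder, a locator, a linker and a filler, held together by two systems of bumps and dents. Stade \cite{s25} also reached $k=4$, with connected tiles, by forcing long sticks into a woven pattern. The MIT--ULB CompGeom Group \cite{mit} obtained $k=3$ in a study of tromino tilings of periodic regions, which involves hardness and drawing theorems for periodic graphs. Demaine and Langerman \cite[Table~1]{dl26} list the case $k=2$ as open.

Our purpose is to give a simple proof of the theorem of Yang and Zhang. The same proof settles the remaining case.

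\begin{theorem}\label{thm_main}
Problem \ref{pro_main} is undecidable for every $k\geq 2$, and in particular for $k=4$.
\end{theorem}

Both of our tiles are unions of copies of one building block with three cells. Every tiling by this block is periodic, and a parity count then forces a copy of the larger tile near every point of a lattice. That copy can slide horizontally, and its position selects a Wang tile. No locator, linker, bump or dent is needed.

Several ingredients come from earlier work. Selecting a Wang tile by sliding an encoder is Ollinger's idea \cite{o09}. Exponentially spaced positions and repeated Wang tiles are used in \cite{yz4}. The closest construction is Kim's pair of tiles in $\Z^3$ \cite{k2}, which encodes Wang tiles by relative displacements and fills the gaps with thickened dominoes. Assembling several tiles from a common rigid block also appears there and in \cite{gt23}. The new point is to use a block that fixes the periods of a tiling but leaves the arrangement within one period free.

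Section \ref{sec_bb} describes the tilings by the building block, and Section \ref{sec_2t} constructs the two tiles. Theorem \ref{thm_main} is proved in Section \ref{sec_proof}, and Section \ref{sec_remark} records what remains open.

\section{Building Blocks}\label{sec_bb}

Let $N$ be an odd positive integer. The \textit{building block} is the stretched L-tromino
$$B=\{(0,0),\,(N,0),\,(0,1)\}.$$
We call $E\subseteq\Z^2$ a \textit{pattern} if the blocks $z+B$, $z\in E$, partition $\Z^2$. A \textit{run} of $E$ is a maximal set of horizontally consecutive cells of $E$ (see Figure \ref{fig_pattern}). Put
$$v_1=(N,1),\qquad v_2=(0,3),\qquad \lambda_p=p_1v_1+p_2v_2\quad\text{for }p=(p_1,p_2)\in\Z^2 .$$
The lattice $\Lambda=\{\lambda_p: p\in\Z^2\}$ is the kernel of the homomorphism
$$\varphi:\Z^2\to\Z/3N\Z,\qquad \varphi(x,y)=x-Ny .$$

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=0.3]
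\draw[gray!40] (-10,2) grid (-4,4);
\foreach \x/\y in {-10/2,-5/2,-10/3}
  {\draw[fill=gray!50] (\x,\y) rectangle ++(1,1);}
\node at (-7,0.8) {$B$};
\begin{scope}
\clip (0,0) rectangle (25,7);
\foreach \i in {0,...,4}
{\foreach \j in {-2,...,2}
 {\fill[orange!60] (5*\i,\i+3*\j) rectangle ++(3,1);
  \fill[gray!40] (5*\i+3,\i+3*\j+2) rectangle ++(2,1);}}
\end{scope}
\draw[gray!60] (0,0) grid (25,7);
\end{tikzpicture}
\end{center}
\caption{The building block and a pattern (shaded) for $N=5$. The runs of odd length are orange.}\label{fig_pattern}
\end{figure}

The first half of the next lemma is the familiar rigidity of translational tilings by an L-tromino.

\begin{lemma}\label{lem_odd}
Every pattern $E$ satisfies $E+\Lambda=E$ and has a run of finite odd length.
\end{lemma}

\begin{proof}
Let $z\in E$, and write $B=\{a,b,c\}$ in any order. The cell $z+a+b-c$ lies in a block $z'+B$ with $z'\in E$, so $z'$ is one of $z+b-c$, $z+a-c$ and $z+a+b-2c$. In the first two cases $z'\neq z$, but $z'+c$ lies in both $z'+B$ and $z+B$. Hence $z+a+b-2c\in E$. Thus $E$ is closed under adding $(N,1)$, $(-2N,1)$ and $(N,-2)$. These vectors sum to zero, so $E$ is also closed under subtracting them. They generate $\Lambda$, so $E+\Lambda=E$.

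Since the cell $(x,0)$ is covered once, exactly one of $(x,0)$, $(x-N,0)$ and $(x,-1)$ lies in $E$. By periodicity, we may replace the last of these by $(x+N,0)$. Therefore any $3N$ consecutive cells of row $0$ include exactly $N$ cells of $E$. Choose $(x,0)\notin E$. Then $(x+3N,0)\notin E$, and the runs between these two cells have total length $N$. One of them has odd length.
\end{proof}

Within one period, on the other hand, a pattern can be chosen freely.

\begin{lemma}\label{lem_free}
Let $J$ consist of one cell from each of the columns $0,1,\dots,N-1$. Then the sets $J+\lambda$, $\lambda\in\Lambda$, are pairwise disjoint, and their union is a pattern.
\end{lemma}

\begin{proof}
The values of $\varphi$ on $J$ represent each residue modulo $N$ once, and $\varphi(B)=\{0,N,2N\}$. Hence every cell is uniquely of the form $j+\lambda+b$ with $j\in J$, $\lambda\in\Lambda$ and $b\in B$.
\end{proof}

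\section{The Set of Two Tiles}\label{sec_2t}

Let $W$ be a nonempty finite set of Wang tiles. We first express its matching rules by differences of integers. Let $w_1,\dots,w_n$ be a list in which each member of $W$ appears twice. Write $e_1=(1,0)$ and $e_2=(0,1)$, and put $K=4^n$ and
\begin{align*}
\Delta_0&=\{4^j-4^i: 1\leq i,j\leq n\},\\
\Delta_r&=\{4^j-4^i: i\neq j,\text{ and $w_i$ at $(0,0)$ matches $w_j$ at $e_r$}\}\qquad(r=1,2).
\end{align*}

\begin{lemma}\label{lem_diff}
The set $W$ tiles the plane if and only if there is a function $h:\Z^2\to\{0,1,\dots,K\}$ such that
\begin{enumerate}
\item[(a)] $h(q)-h(p)\in\Delta_0$ for all $p,q\in\Z^2$;
\item[(b)] $h(p+e_r)-h(p)\in\Delta_r$ for all $p\in\Z^2$ and $r=1,2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a Wang tiling, let $t(p)$ be the first index of the tile at $p$ if $p_1+p_2$ is even, and its second index otherwise. Neighbors receive different indices, so $h(p)=4^{t(p)}$ works.

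Conversely, let $h$ be given. By uniqueness of base $4$ expansions, a sum of at most three powers of $4$ determines its exponents, with multiplicity. Write each nonzero value of $h(p)-h(0,0)$ as $4^j-4^i$, and collect the resulting pairs $(i,j)$, all of which have $i\neq j$. For two such pairs $(i,j)$ and $(i',j')$, condition (a) gives exponents $a,b$ with
$$4^j+4^{i'}+4^a=4^i+4^{j'}+4^b .$$
If $i\neq i'$ and $j\neq j'$, then at least two terms on the left have exponents outside $\{i,j'\}$, and at most one on the right does. So any two pairs agree in a coordinate. It follows that all pairs agree in the same coordinate: for instance, if $(i,j)$ and $(i,j')$ occur with $j\neq j'$, then every pair must begin with $i$.

Consequently $h(p)=\gamma+4^{t(p)}$ for all $p$, or $h(p)=\gamma-4^{t(p)}$ for all $p$, with a constant $\gamma$ and a function $t:\Z^2\to\{1,\dots,n\}$. (Points with $h(p)=h(0,0)$ fit either form.) In the second case, $p\mapsto-h(-p)$ has the first form and still satisfies (b). So in both cases we obtain a function $t$ with $4^{t(p+e_r)}-4^{t(p)}\in\Delta_r$ for all $p$ and $r=1,2$. A nonzero difference $4^j-4^i$ determines $i$ and $j$. Hence placing $w_{t(p)}$ at $p$ gives a Wang tiling.
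\end{proof}

Now fix $N=22K+3$. A \textit{domino} always means two horizontally adjacent cells. Put
$$D_m=\{(2m+1,0),\,(2m+2,0)\}\quad(m\in\Z),\qquad c_0=K,\quad c_1=5K,\quad c_2=9K .$$
Let $A$ be the union of the following pairwise disjoint parts (see Figure \ref{fig_A}):
\begin{itemize}
\item the \textit{pointer}, which is the single cell $(0,0)$;
\item for $r=0,1,2$, the \textit{comb} $C_r$, whose \textit{teeth} are the dominoes $D_{c_r+\delta}$ with $|\delta|\leq K$ and $\delta\notin\Delta_r$;
\item the three \textit{probes} $P_0=D_{c_0}+(0,1)$, $P_1=D_{c_1}-v_1$ and $P_2=D_{c_2}-v_2$.
\end{itemize}
Our two tiles are the \textit{filler} $D_0+B$ and the \textit{encoder} $A+B$.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=0.17]
\draw[dotted] (-27,0.5)--(42,0.5);
\draw[fill=black] (0,0) rectangle (1,1);
\foreach \m in {1,3,9,10,11,17,18,19}
  {\draw[fill=orange!60] (2*\m+1,0) rectangle ++(2,1);}
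\foreach \x/\y in {5/1,-26/-1,37/-3}
  {\draw[fill=violet!50] (\x,\y) rectangle ++(2,1);}
\node at (6,3.6) {\small $P_0$};
\node at (-25,-2.6) {\small $P_1$};
\node at (34.8,-2.6) {\small $P_2$};
\node at (6,-1.8) {\small $C_0$};
\node at (22,2.6) {\small $C_1$};
\node at (38,2.6) {\small $C_2$};
\end{tikzpicture}
\end{center}
\caption{The set $A$ for the toy parameters $K=2$, $\Delta_0=\{0,\pm2\}$ and $\Delta_1=\Delta_2=\{\pm2\}$. The pointer is black.}\label{fig_A}
\end{figure}

The segment $\{0,\dots,N-1\}\times\{0\}$ consists of $(0,0)$ and $D_0,\dots,D_{11K}$. For $H\subseteq\{0,\dots,K\}$, the \textit{track} $J_H$ is obtained from this segment by raising each domino $D_{K+s}$, $s\in H$, by one unit. By Lemma \ref{lem_free}, $J_H+\Lambda$ is a pattern.

\begin{lemma}\label{lem_cut}
The filler and the encoder admit a tiling if and only if some pattern can be partitioned into dominoes and translates of $A$.
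\end{lemma}

\begin{proof}
Since $0\in\Delta_0$, the domino $D_K$ is not a tooth. So both $D_0$ and $A$ lie in the pattern $J_{\{0\}}+\Lambda$, and the two tiles are \emph{disjoint} unions of the blocks $z+B$ with $z\in D_0$ and $z\in A$, respectively. Cutting every tile of a tiling into these blocks gives a pattern with the required partition. Conversely, adding $B$ to every piece of such a partition gives a tiling.
\end{proof}

\section{Periodic Pattern with Sliding Encoders}\label{sec_proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We show that a partition as in Lemma \ref{lem_cut} exists if and only if a function $h$ as in Lemma \ref{lem_diff} exists. In both directions, $h$ describes the translates
$$A_p=A+\lambda_p+(2h(p),0),\qquad p\in\Z^2 .$$
Their teeth and probes are located as follows.
\begin{enumerate}
\item[(T)] The teeth of the comb $C_r$ of $A_p$ are the dominoes $D_{c_r+s}+\lambda_p$ with $|s-h(p)|\leq K$ and $s-h(p)\notin\Delta_r$.
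\item[(P)] The probe $P_0$ of $A_p$ is $D_{K+h(p)}+\lambda_p+(0,1)$. For $r=1,2$, the probe $P_r$ of $A_{p+e_r}$ is $D_{c_r+h(p+e_r)}+\lambda_p$.
\end{enumerate}

First suppose that a pattern $E$ is partitioned into dominoes and translates of $A$. Splitting each translate of $A$ further, we get a partition of $E$ into dominoes and pointers.

\begin{itemize}
\item \textbf{Parity forces a lattice of encoders.} By Lemma \ref{lem_odd}, $E$ has a run $R$ of odd length, and the sets $R+\lambda_p$ are distinct runs of $E$. Translate everything so that the rightmost cell of $R$ is $(2K,0)$. A domino of the partition that meets a run lies inside it. Hence $R+\lambda_p$ contains a pointer, and its rightmost pointer is followed by an even number of cells of the run. This pointer is therefore $\lambda_p+(2h(p),0)$ for an integer $h(p)\leq K$. With this $h$, the sets $A_p$ are distinct pieces of the partition.

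\item \textbf{The probe $P_0$ bounds $h$ and enforces (a).} A pattern cannot contain both $z$ and $z+(0,1)$, since their blocks overlap. As the probe $P_0$ of $A_q$ lies in $E=E+\Lambda$, we get
\begin{equation}\label{eq_gap}
(D_{K+h(q)}+\lambda_p)\cap E=\emptyset\qquad\text{for all }p,q\in\Z^2 .
\end{equation}
The run $R$ contains all cells from $(2h(q),0)$ to $(2K,0)$. If $h(q)<0$, these include $D_{K+h(q)}$, contrary to \eqref{eq_gap}. So all values of $h$ lie in $\{0,\dots,K\}$, and any two differ by at most $K$. By \eqref{eq_gap}, $D_{K+h(q)}+\lambda_p$ is not a tooth of $A_p$. Thus $h(q)-h(p)\in\Delta_0$ by (T).

\item \textbf{The probes $P_1$ and $P_2$ enforce (b).} For $r=1,2$, the domino $D_{c_r+h(p+e_r)}+\lambda_p$ belongs to $A_{p+e_r}$ by (P), so it is not a tooth of $A_p$. Thus $h(p+e_r)-h(p)\in\Delta_r$ by (T).
\end{itemize}

Conversely, let $h$ be as in Lemma \ref{lem_diff}, and let $H$ be its set of values. We partition the pattern $J_H+\Lambda$, which is the disjoint union of the tracks $J_H+\lambda_p$.

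\begin{itemize}
\item \textbf{Each track splits into a pointer and dominoes.} Fix $p$ and write $a=h(p)$. Cut $J_H$ into $a$ dominoes covering the columns $0,\dots,2a-1$, the cell $(2a,0)$, and the dominoes $D_a,\dots,D_{11K}$, of which those with index in $K+H\subseteq[K,2K]$ are raised. Translate these pieces by $\lambda_p$ (see Figure \ref{fig_track}). The single cell becomes the pointer of $A_p$.

\item \textbf{The teeth and probes occupy distinct dominoes.} Assign to this track all teeth of $A_p$, the probe $P_0$ of $A_p$, and the probe $P_r$ of $A_{p+e_r}$ for $r=1,2$. By (T) and (P), the teeth of $C_r$ and the probe $P_r$ have indices in $[c_r+a-K,\,c_r+a+K]$. These three intervals are disjoint and lie in $[a,11K]$. For $r=0$, the probe is the raised domino of index $K+a$, and by (a) no tooth has its index in $K+H$. For $r=1,2$, the interval contains no raised index, and by (b) the probe is not a tooth. So the assigned teeth and probes are distinct pieces of the track.
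\end{itemize}
Every pointer, tooth and probe of every $A_p$ has now been placed in exactly one track. Hence the $A_p$ are disjoint subsets of $J_H+\Lambda$, and the unused pieces, all of them dominoes, complete the partition.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=0.22]
\begin{scope}[yshift=4cm]
\node[left] at (-0.5,0.5) {\small $h(p)=0$};
\draw[fill=black] (0,0) rectangle (1,1);
\foreach \m in {0,5,6,7,8,13,14,15,16,21,22}
  {\draw (2*\m+1,0) rectangle ++(2,1);}
\draw (9,1) rectangle ++(2,1);
\foreach \m in {1,3,9,10,11,17,18,19}
  {\draw[fill=orange!60] (2*\m+1,0) rectangle ++(2,1);}
\foreach \m/\y in {2/1,12/0,20/0}
  {\draw[fill=violet!50] (2*\m+1,\y) rectangle ++(2,1);}
\end{scope}
\node[left] at (-0.5,0.5) {\small $h(p)=2$};
\draw (0,0) rectangle (2,1);
\draw (2,0) rectangle (4,1);
\draw[fill=black] (4,0) rectangle (5,1);
\foreach \m in {6,7,8,9,14,15,16,17,22}
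  {\draw (2*\m+1,0) rectangle ++(2,1);}
\draw (5,1) rectangle ++(2,1);
\foreach \m in {3,5,11,12,13,19,20,21}
  {\draw[fill=orange!60] (2*\m+1,0) rectangle ++(2,1);}
\foreach \m/\y in {4/1,10/0,18/0}
  {\draw[fill=violet!50] (2*\m+1,\y) rectangle ++(2,1);}
\end{tikzpicture}
\end{center}
\caption{Two fillings of the track $J_{\{0,2\}}$ for the parameters of Figure \ref{fig_A}. Teeth are orange, probes are purple, and the white dominoes become fillers.}\label{fig_track}
\end{figure}

By Lemmas \ref{lem_diff} and \ref{lem_cut}, the filler and the encoder admit a tiling if and only if $W$ tiles the plane. Both tiles are computable from $W$, so Theorem \ref{thm_berger} gives the case $k=2$. For $k>2$, add $k-2$ new tiles of different sizes, each a disjoint union of at least two fillers. They can be cut back into fillers, so they do not affect the existence of a tiling.
\end{proof}

\section{Conclusion}\label{sec_remark}

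Problem \ref{pro_main} has an analogue in every dimension.

\begin{problem}[Translational tiling of $\Z^d$ with $k$ tiles]\label{pro_gen}
Fix $d,k\geq1$. Given $k$ finite subsets of $\Z^d$, decide whether $\Z^d$ can be partitioned into translates of them.
\end{problem}

This problem is decidable for $d=1$ and for $(d,k)=(2,1)$, and Demaine and Langerman have recently shown it to be undecidable for all $d\geq3$, even with one tile (see \cite[Table~1]{dl26}). Theorem \ref{thm_main} covers every other pair $(d,k)$.

Our argument depends on the building block being disconnected. For connected polyominoes in the plane, the best bound that we know is Stade's $k=4$ \cite{s25}, and we leave open whether two or three connected polyominoes suffice.

\end{document}
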